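\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bF}{\mathbf F}
\newcommand{\bg}{\mathbf g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Span}{\operatorname{span}}
\renewcommand{\tilde}{\widetilde}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oqn}[thm]{Question}

\title[One-sided minimal surfaces in $\RP^3$]{One-sided minimal surfaces of prescribed genus\\ in projective 3-space}
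\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every metric of positive Ricci curvature on $\RP^3$ admits an embedded non-orientable minimal surface of each odd genus other than $3$. This is sharp: even genus is excluded by topology, and genus $3$ does not occur in the round metric. In particular, we determine which closed surfaces embed minimally in the round $\RP^3$.
\end{abstract}
\maketitle

\section{Introduction}

Lawson \cite{Law70} proved that every closed orientable surface embeds minimally in the round $3$-sphere, and Karpukhin--Kusner--McGrath--Stern \cite{KKMS24} solved the corresponding free boundary problem in the unit ball. Both constructions rely on symmetry. Min-max theory has recently made it possible to prescribe the topology without any symmetry. Following the multiplicity one theorem of Wang--Zhou \cite{WZ23}, Chu--Li \cite{CL24} found five minimal tori, and Chu \cite{Chu25} found minimal surfaces of every genus, in every $3$-sphere of positive Ricci curvature. The general mechanism was isolated by Chu--Li--Wang \cite{CLW25,CLW26}: a family of singular surfaces whose genus cannot be lowered by pinching detects a minimal surface of that genus. See \cite{SSWZ26,KS26} for free boundary disks and annuli.

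These min-max results concern orientable surfaces that separate. The simplest $3$-manifold containing non-orientable surfaces is $\RP^3$. Let $N_n$ be the non-orientable surface of genus $n$, that is, the connected sum of $n$ projective planes. It embeds in $\RP^3$ if and only if $n$ is odd \cite{BW69}. In the round metric, the planes realize $n=1$, and the quotients of Lawson's surfaces $\xi_{2a,2b}$ realize the other $n\equiv1\pmod 4$. Further values come from other symmetric surfaces, such as the genus six surface of \cite{KPS88}. On the other hand, Ros \cite{Ros95} showed that $n=3$ is impossible. For a general metric of positive Ricci curvature there is a minimal projective plane \cite{MSY82}, and in fact there are four \cite{LWY25}. We know of no earlier result that covers all $n\equiv 3\pmod 4$, $n\geq7$, in the round metric, or any given $n>1$ in a general metric of positive Ricci curvature.

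\begin{oqn}
Which non-orientable surfaces embed minimally in the round $\RP^3$? Which of them do so for every metric of positive Ricci curvature?
\end{oqn}

The two questions have the same answer.

\begin{thm}\label{thm:main}
Let $\bg$ be a metric of positive Ricci curvature on $\RP^3$. For every odd $n\neq3$, there is an embedded minimal surface in $(\RP^3,\bg)$ diffeomorphic to $N_n$.
\end{thm}

\begin{cor}\label{cor:round}
A closed connected surface embeds minimally in the round $\RP^3$ if and only if it is orientable of positive genus, or non-orientable of odd genus different from $3$.
\end{cor}

Here is the setting of the proof. We use families of surfaces in $\RP^3$ with finitely many singular points, each \emph{marked} by a map from $N_n$. A member is \emph{degenerate} if its marking crushes a non-zero class of $H_1(N_n;\Z_2)$ to a point. A \emph{collapsing deformation} moves a family by isotopies and by maps that shrink balls to points. The definitions are in \S\ref{sect:prelim}. Theorem \ref{thm:main} follows from two statements. The first is a one-sided counterpart of \cite[Theorem 1.2]{CLW25}.

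\begin{thm}\label{thm:reduction}
Let $n$ be odd. Suppose that some metric of positive Ricci curvature on $\RP^3$ admits no embedded minimal $N_n$. Then every family marked by $N_n$ has a collapsing deformation to a family whose members are all degenerate.
\end{thm}

\begin{thm}\label{thm:family}
For every odd $n\geq5$, there is a family marked by $N_n$ that has no collapsing deformation to a family whose members are all degenerate.
\end{thm}

\subsection{Main ideas}

\subsubsection{Repetitive min-max and genus reduction}
Theorem \ref{thm:reduction} rests on the key idea of \cite{CLW25}, which develops the repetitive min-max of \cite{CL24}. If min-max produces a surface $\Gamma$ of too small a genus, then the members near $\Gamma$ contain short non-trivial loops. One destroys these loops continuously across the family, and runs min-max again on what is left. The cost in area is paid by first descending along the unstable directions of $\Gamma$.

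We change the implementation in two places. First, we do no surgery. We compose maps that collapse balls, at a hierarchy of radii, so the balls need not be disjoint. Second, we force the members of large area to be close to $\Gamma$ by enlarging the metric away from $\Gamma$. This works because a one-sided surface cannot cancel itself modulo $2$.

\subsubsection{The family}
A plane and a Clifford torus in $\RP^3$ can be made to cross along one circle. We resolve the crossing according to the sign of a trigonometric polynomial with $2k$ zeros, as Chu \cite{Chu25} does for two spheres in $S^3$. The result has genus $n=2k+1$. The gaps between the zeros give $2k-1$ parameters. One more comes from letting the torus sweep out $\RP^3$.

The obstruction has two layers, again as in \cite{Chu25}. There the bottom layer is the absence of genus zero $5$-sweepouts. Here it comes from Ros's theorem, the very exception in Theorem \ref{thm:main}. Since the round metric has no minimal $N_3$, every family of genus at most $3$ can be pulled close to the planes. This assigns a degree to suitable $3$-parameter families, and a reflection symmetry shows that ours has odd degree. For the top layer we use a covering argument of Knaster--Kuratowski--Mazurkiewicz type. It shows that this degree would vanish if all members could be made degenerate.

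\subsection{Organization}
In \S\ref{sect:prelim} we give the definitions and state the tools. In \S\ref{sect:deduce} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:round}. Theorems \ref{thm:reduction} and \ref{thm:family} are proved in \S\ref{sect:repetitive} and \S\ref{sect:family}. In \S\ref{sect:collapse} we find the short loops and collapse them. The appendices contain the proofs of the two min-max statements and of Ros's theorem.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notations}
Let $M=\RP^3$, let $\tau$ be the antipodal map of $S^3$, and let $\tilde A\subset S^3$ be the preimage of $A\subset M$. Homology has $\Z_2$ coefficients, and $\xi$ generates $H^1(M)$.

A \emph{one-sided surface} is a closed connected non-orientable surface smoothly embedded in $M$. A closed connected embedded surface $S$ is one-sided exactly when $[S]\neq0$ in $H_2(M)$. In that case $w_1(S)=\xi|_S$, and the genus $b_1(S)$ is odd because $\chi(S)\equiv\xi^3[M]\pmod 2$. The preimage $\tilde S$ is the orientation cover, of genus $b_1(S)-1$, and $\tau$ exchanges the two components of $S^3\setminus\tilde S$. We always choose one of these components $E$, called the \emph{side} of $S$, and usually omit it from the notation.

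We write $\bF$ for a distance that induces varifold convergence of the surfaces together with $L^1$ convergence of their sides. This is equivalent to $L^1$ convergence of the sides together with convergence of the areas \cite[Lemma A.1]{CLW25}. When we say that $S$ is close to a given surface $\Gamma$, either side of $\Gamma$ may be used.

\subsection{Surfaces with singularities}
The next definition adapts one from \cite{CL24,CLW25}.

\begin{defn}\label{def:punctate}
A compact set $S\subset M$, with a side $E$, is a \emph{punctate surface} if there are a finite set $P\subset M$ and one-sided surfaces $S_j$ of bounded genus such that:
\begin{itemize}
\item $S\setminus P$ is a smooth embedded surface of finite area;
\item $S_j\to S$ in $\bF$, and smoothly with multiplicity one on compact subsets of $M\setminus P$.
\end{itemize}
We let $\kappa(S)$ be the rank of the intersection form on $H_1(S\setminus P)$. It does not depend on $P$.
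\end{defn}

Cycles in $S\setminus P$ persist in $S_j$ for large $j$, so $\kappa(S)\leq\liminf b_1(S_j)$.

\begin{lem}\label{lem:lsc}
If punctate surfaces $S_i$ converge in $\bF$ to a one-sided surface $\Gamma$, then $b_1(\Gamma)\leq\kappa(S_i)+1$ for large $i$.
\end{lem}
\begin{proof}
The preimage of the regular part of $S_i$ is its orientation cover, so it has total genus at most $\kappa(S_i)$. By \cite[Lemma 2.5]{CLW25}, a separating punctate surface that is $\bF$-close to $\tilde\Gamma$ has genus at least that of $\tilde\Gamma$, which is $b_1(\Gamma)-1$.
\end{proof}

\begin{defn}
Let $\Sigma\cong N_n$. A continuous map $u:\Sigma\to M$ is a \emph{marking} of $S$ if the surfaces $S_j$ in Definition \ref{def:punctate} can be taken to be the images of topological embeddings $u_j:\Sigma\to M$ that converge uniformly to $u$.

A class in $H_1(\Sigma)$ is \emph{collapsed} by $u$ if it is represented by cycles whose images under $u$ have arbitrarily small diameter. The marked surface is \emph{degenerate} if some non-zero class is collapsed.
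\end{defn}

For each class, being collapsed is a closed condition on $u$. It is preserved when $u$ is followed by a continuous map.

\begin{lem}\label{lem:rank}
Let $S$ be marked by $u$, and let $K\subset H_1(\Sigma)$ be the span of the collapsed classes. Then $e\cdot e=0$ for all $e\in K$, and $\kappa(S)$ is at most the rank of the intersection form on $K^\perp$.
\end{lem}
\begin{proof}
We have $e\cdot e=w_1(e)=\xi(u_*e)$, and small cycles are trivial in $M$. This proves the first claim.

Each of the finitely many collapsed classes has representatives whose images shrink to a single point. Add these points to $P$. Any finite set of cycles in $S\setminus P$ persists in $u_j(\Sigma)$ for large $j$, at a definite distance from $P$. Pulled back to $\Sigma$, these cycles keep their intersection numbers, and they miss suitable representatives of all collapsed classes.
\end{proof}

\subsection{Families and deformations}
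A \emph{family} is an $\bF$-continuous map $\Phi$ from a compact set $X\subset\R^d$ to punctate surfaces, with uniform bounds on $\#P$ and on the genus of the $S_j$. It is \emph{marked} if its members have markings $u_x:\Sigma\to M$ that depend continuously on $x$.

An \emph{isotopy} of $\Phi$ is generated by time-dependent vector fields on $M$ that depend continuously on $x$. By Dugundji's theorem, an isotopy defined over a closed subset of $X$ extends to $X$.

Fix a smooth function $\lambda\geq0$ with $\lambda=0$ on $[0,1]$, $\lambda'>0$ on $(1,\infty)$, $\lambda(s)\le s$, and $\lambda(s)=s$ for $s\geq2$. For $p\in M$, small $r>0$ and $a\in[0,1]$, define in normal coordinates at $p$
\[
\varphi^a_{p,r}(y)=(1-a)\,y+a\,r\lambda(|y|/r)\,\frac{y}{|y|}.
\]
This smooth map preserves $B_{2r}(p)$, is the identity outside it, moves points by at most $2r$, and has Lipschitz constant at most a fixed $C_0$. It is a diffeomorphism for $a<1$. For $a=1$ it sends $\overline{B_r(p)}$ to $p$, and maps the complement diffeomorphically onto $M\setminus\{p\}$.

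\begin{defn}
A \emph{collapsing deformation} of a marked family is a finite concatenation of isotopies and of homotopies $(t,x)\mapsto\varphi_{p,r}^{t\,a(x)}$, where $a:X\to[0,1]$ is continuous. These maps act on the surfaces, their sides and their markings.
\end{defn}

A collapsing deformation is a marked family over $[0,1]\times X$. Indeed, pushing varifolds forward by smooth maps is continuous, and $\varphi^1_{p,r}$ is injective outside the ball on which its Jacobian vanishes. Moreover, $\varphi^1_{p,r}$ is a smooth limit of diffeomorphisms, so each step adds at most one point to $P$. Along a collapsing deformation, collapsed classes stay collapsed.

\subsection{Min-max theorems}
Let $X_0\subset X$ be closed, possibly empty. Let $\Lambda$ be the set of families obtained from $\Phi$ by isotopies that are trivial over $X_0$. The \emph{width} is
\[
L=\inf_{\Psi\in\Lambda}\max_{x\in X}\area(\Psi(x)).
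\]
It is positive, since every member represents the non-zero class of $H_2(M)$.

\begin{thm}\label{thm:minmax}
Suppose that $\Ric_\bg>0$ and that $\area(\Phi(x))<L$ for all $x\in X_0$. Then there is a one-sided minimal surface $\Gamma$ of area $L$ which is an $\bF$-limit of members of families in $\Lambda$. In particular, $b_1(\Gamma)\leq1+\max_x\kappa(\Phi(x))$.
\end{thm}

This is a form of the multiplicity one theorem of \cite{WZ23}. It was adapted to smooth one-sided families in \cite{LWY25}, and to separating punctate families in \cite{CL24}. We derive the version above from the regularity results of \cite{WZ23} in Appendix \ref{app:minmax}. The next lemma is the one-sided case of the local min-max theorem of White \cite{Whi94} and Marques--Neves \cite{MN21}. It is proved in Appendix \ref{app:local}.

\begin{lem}\label{lem:local}
Let $\Gamma$ be a non-degenerate one-sided minimal surface of area $L$ and index $l\geq0$. There are a closed ball $B\subset\R^l$ centered at $0$, vector fields $Y_1,\dots,Y_l$ on $M$, and constants $c,\delta_0>0$ with the following property. Let $F_v$ be the time-one flow of $\sum v_iY_i$. If $S$ is a punctate surface with $\bF(S,\Gamma)<\delta_0$, then $A_S(v)=\area(F_vS)$ is strictly concave on $B$, and
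\[
\max_BA_S\geq L,\qquad A_S\leq L-2c\ \text{ on }\partial B.
\]
\end{lem}

\subsection{Genus reduction}
The following replaces the pinch-off proposition \cite[Proposition 6.1]{CLW25}. It is proved in \S\ref{sect:collapse}.

\begin{prop}\label{prop:collapse}
Let $\cK$ be a set of one-sided surfaces of genus less than $n$ that is compact in the smooth topology. For all $d$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\Phi$ be a family over $X\subset\R^d$ marked by $N_n$. Let $X_1\subset X$ be a closed set over which $\Phi$ is $\delta$-close to $\cK$, and let $a:X\to[0,1]$ be continuous. Then $\Phi$ has a collapsing deformation such that:
\begin{enumerate}
\item it is trivial where $a=0$;
\item over $X_1$, at all times, the area increases by at most $\varepsilon$, and the side changes on a set of volume at most $\varepsilon$;
\item the final member is degenerate if $x\in X_1$ and $a(x)=1$.
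\end{enumerate}
\end{prop}

Finally, we record the obstruction found by Ros. A short proof is included in Appendix \ref{app:ros}.

\begin{thm}[{\cite{Ros95}}]\label{thm:ros}
The round $\RP^3$ contains no embedded minimal $N_3$.
\end{thm}

\section{Proof of Theorem \ref{thm:main} via Theorems \ref{thm:reduction} and \ref{thm:family}}\label{sect:deduce}

For odd $n\geq5$, Theorem \ref{thm:family} says that the conclusion of Theorem \ref{thm:reduction} fails. So every metric of positive Ricci curvature admits an embedded minimal $N_n$. For $n=1$ the same reasoning applies to the family consisting of one plane: by Lemma \ref{lem:rank}, a surface marked by $N_1$ is never degenerate. This proves Theorem \ref{thm:main}.

The non-orientable part of Corollary \ref{cor:round} follows from Theorems \ref{thm:main} and \ref{thm:ros}. An embedded minimal sphere would lift to two disjoint minimal spheres, contradicting Frankel's theorem \cite{Fra66}. For $g\geq1$, the map $\tau$ preserves Lawson's surface $\xi_{2g-1,1}$ and each of its sides, so the quotient is an orientable minimal surface of genus $g$. \qed

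\section{Proof of Theorem \ref{thm:reduction}: Repetitive min-max}\label{sect:repetitive}

Let $\bg$ have positive Ricci curvature and no embedded minimal $N_n$. We apply the Choi--Schoen theorem \cite{CS85} to preimages in $S^3$: one-sided minimal surfaces of a fixed genus, for metrics converging smoothly to $\bg$, converge smoothly along a subsequence. Hence the hypothesis on $\bg$ is open. By \cite{Whi91} and \cite[Proposition 8.5]{MN21} (see \cite[Remark 1.5]{CLW25}), we may therefore assume that the one-sided minimal surfaces of genus at most $n$ are non-degenerate and have distinct areas. By compactness there are finitely many of them.

Let $\Phi$ be a family over $X$ marked by $N_n$. Let $X'$ be the closure of the set of parameters of non-degenerate members. Suppose that $X'\neq\emptyset$, and let $L$ be the width of $\Phi|_{X'}$, with $X_0=\emptyset$. By Theorem \ref{thm:minmax}, $L$ is the area of a one-sided minimal surface $\Gamma$ of genus at most $n+1$. This genus is odd and is not $n$, so it is less than $n$.

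We will find a collapsing deformation after which the area is less than $L$ on the new set $X'$. The next width is then a smaller element of the same finite set of areas. So after finitely many stages $X'$ is empty, which proves the theorem. All data below are chosen over $X'$ and extended to $X$. The members outside $X'$ remain degenerate.

\medskip
\noindent\textbf{Step 1. Concentration near $\Gamma$.}
Let $\phi\geq0$ be a smooth function whose zero set is $\Gamma$, and let $\bg_t=(1+t\phi)\bg$. The surface $\Gamma$ is minimal for $\bg_t$, with area $L$. Let $L(t)$ be the width of $\Phi|_{X'}$ for $\bg_t$. Then $L(t)\to L$ as $t\to0$.

For small $t$, Theorem \ref{thm:minmax} gives a one-sided $\bg_t$-minimal surface $\Gamma_t$ of area $L(t)$ and genus at most $n$. By compactness and the distinctness of areas, $\Gamma_t\to\Gamma$ smoothly. Since $\Gamma$ is non-degenerate, the implicit function theorem gives $\Gamma_t=\Gamma$ for small $t$. Fix $t>0$ with $L(t)=L$. Then, for any $\eta>0$, we can arrange by an isotopy that
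\begin{equation}\label{eq:penalty}
\area(\Phi(x))+t\int_{\Phi(x)}\phi\leq L+\eta\qquad\text{for all }x\in X'.
\end{equation}

We claim that the members of area at least $L-4\eta$ converge uniformly to $\Gamma$ in $\bF$ as $\eta\to0$. By \eqref{eq:penalty}, their areas tend to $L$, and their area outside any neighborhood of $\Gamma$ tends to $0$. So an $L^1$ limit $E$ of their sides has no boundary outside $\tilde\Gamma$. Since $\tau E$ is the complement of $E$, the set $E$ is a side of $\Gamma$. This proves the claim.

\medskip
\noindent\textbf{Step 2. Descent.}
Take $B$, $F_v$, $c$ and $\delta_0$ from Lemma \ref{lem:local}. Take $\delta$ from Proposition \ref{prop:collapse}, with $\cK=\{F_v\Gamma:v\in B\}$ and $\varepsilon=c$. Write $A(x)=\area(\Phi(x))$ and $X_1=\{x\in X':A(x)\geq L-4\eta\}$. By Step 1, we can fix $\eta$ so small that, over $X_1$, the surface $\Phi(x)$ is $\delta_0$-close to $\Gamma$ and every $F_v\Phi(x)$ is $\delta$-close to $\cK$.

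For $x\in X_1$, let $v_*(x)\in B$ be the maximum point of $A_{\Phi(x)}$. It is continuous in $x$, and it is non-zero when $A(x)<L$. In that case let $v_\partial(x)\in\partial B$ be the point in the direction of $-v_*(x)$. By concavity, $A_{\Phi(x)}$ is non-increasing along the segment from $0$ to $v_\partial(x)$. (If $l=0$, no $x\in X_1$ has $A(x)<L$.)

Let $\beta:\R\to[0,1]$ be continuous, equal to $1$ on $[L-3\eta,L-2\eta]$, and zero outside $(L-4\eta,L-\eta)$. Move $\Phi(x)$ by $F_v$ with $v=\beta(A(x))\,v_\partial(x)$, taking $v=0$ where $\beta(A(x))=0$. No area increases. Where $L-3\eta\leq A\leq L-2\eta$, the new area is at most $L-2c$.

\medskip
\noindent\textbf{Step 3. Collapse.}
Apply Proposition \ref{prop:collapse}, with a function $a$ that is $0$ where $A\leq L-3\eta$ and $1$ where $A\geq L-2\eta$. The members with $A\geq L-2\eta$ become degenerate. Those with $L-3\eta\leq A\leq L-2\eta$ have area at most $L-c$, and the others have area at most $L-3\eta$. So the area is less than $L$ on the new set $X'$. \qed

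\section{Proof of Theorem \ref{thm:family}: A family that cannot be collapsed}\label{sect:family}

In this section $M$ has the round metric. We write $n=2k+1$ with $k\geq2$, and set $m=2k-4$.

\subsection{Resolving a plane and a torus}
View $S^3$ as the unit sphere in $\mathbb C^2$, and set
\[
y_1=\operatorname{Im}z_2,\qquad y_2=|z_1|^2-|z_2|^2,\qquad\theta=\arg z_1.
\]
In $M$, the plane $\Pi=\{y_1=0\}$ and the torus $\{y_2=0\}$ cross along one circle. The functions $(y_1,y_2,\theta)$ are coordinates on the solid torus
\[
\cN=\{y_1^2+y_2^2\leq1/16,\ \operatorname{Re}z_2>0\},
\]
which projects injectively onto a neighborhood of that circle.

Fix a cut-off function $\zeta\geq0$ of $y_1^2+y_2^2$, equal to $1$ near the axis of $\cN$ and to $0$ near $\partial\cN$. Fix a small $\epsilon>0$. For a non-zero real trigonometric polynomial $G$ of degree at most $k$, define
\[
f_G=y_1y_2-\epsilon\,\zeta\,\frac{G(\theta)}{\max|G|}\quad\text{on }\cN.
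\]
Extend $f_G$ to $\tau\cN$ as an odd function, and by $y_1y_2$ to the rest of $S^3$. Let $S_G\subset M$ be the projection of its zero set, with side $\{f_G>0\}$.

For small $\epsilon$, the slice of $S_G$ in $\cN$ at the angle $\theta$ is as follows. If $G(\theta)>0$, it consists of two arcs, in the quadrants where $y_1y_2\geq0$, and each is a graph over $y_1-y_2$. If $G(\theta)<0$, it consists of two arcs in the other quadrants, each a graph over $y_1+y_2$. If $G(\theta)=0$, it is the cross $y_1y_2=0$. The only singular points of $S_G$ lie on the axis, at the multiple zeros of $G$.

Finally, let $g_t$ be the projective map induced by $(z_1,z_2)\mapsto(e^tz_1,z_2)$, and set $S_{t,G}=g_t(S_G)$. Let $\rho(z_1,z_2)=(-z_1,-\bar z_2)$. As a map of $\R^4$, this is $\operatorname{diag}(-1,-1,-1,1)$.

\begin{lem}\label{lem:SG}
The surfaces $S_{t,G}$ form a family over any compact set of parameters, and:
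\begin{enumerate}
\item If $G$ has $2j$ zeros, all simple, then $S_G$ is a one-sided surface of genus $2j+1$. In general, if $G$ changes sign $2j$ times, then $\kappa(S_G)\leq2j+1$.
\item $S_{t,-G}=\rho(S_{t,G})$, including the sides.
\item As $t\to\pm\infty$, the surface $S_{t,G}$ converges in $\bF$ to $\Pi$ with side $\{\pm y_1<0\}$, uniformly in $G$.
\end{enumerate}
\end{lem}
\begin{proof}
The surface $S_G$ depends smoothly on the normalized polynomial away from its singular points. Near the axis it meets almost every coordinate line at most $2k$ times, so its area within distance $r$ of the axis is $O(r)$. This gives $\bF$-continuity.

(1) Suppose that the zeros are simple. Outside $\cN$, the surface consists of a disk, a M\"obius band and an annulus. The part in $\cN$ joins these into a connected surface. It has Euler characteristic $-2j$, since $\theta$ has one saddle on it for each zero. So $\chi(S_G)=1-2j$. In general, write $G=HW$, where $H$ has only simple zeros, located at the sign changes of $G$, and $W\geq0$. Then $S_G$ is the limit of the smooth surfaces $S_{H(W+1/i)}$, as in Definition \ref{def:punctate}.

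(2) We have $f_G\circ\rho=f_{-G}$, and $\rho$ commutes with $g_t$.

(3) On $\{|z_1|<1/2\}$, the surface is $\Pi$ and its side is $\{y_1<0\}$. As $t\to+\infty$, the images of this region under $g_t$ exhaust the complement of a circle, and $g_t$ preserves $\Pi$. Outside this region, $g_t$ converges in $C^1$ to a map into a circle, so the remaining area tends to zero. The case $t\to-\infty$ is the same, using $\{|z_2|<1/2\}$.
\end{proof}

\subsection{A degree for families of low genus}
For a punctate surface $S$ with side $E$, let
\[
Z(S)=\int_Ez\in\R^4.
\]
The side has half the volume of $S^3$. By the isoperimetric inequality, $\area(S)\geq2\pi$, and equality forces $E$ to be a hemisphere, for which $Z\neq0$. By compactness of sets of bounded perimeter, there is $w>2\pi$ such that $Z(S)\neq0$ whenever $\area(S)<w$.

\begin{lem}\label{lem:lower}
Let $\Phi$ be a family with $\kappa\leq3$, whose area is less than $w$ over a closed set $X_0$. Then some isotopy, trivial over $X_0$, makes the area less than $w$ everywhere.
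\end{lem}
\begin{proof}
Otherwise the width is at least $w$. Theorem \ref{thm:minmax} then gives a one-sided minimal surface of genus $1$ or $3$ and of area greater than $2\pi$. Genus $3$ is excluded by Theorem \ref{thm:ros}. In genus $1$ the preimage is an equator \cite{Alm66}, so the area is $2\pi$.
\end{proof}

Call such an isotopy a \emph{lowering}. Composing the lowered family with $Z$ gives a map $Z':X\to\R^4\setminus\{0\}$.

By Lemma \ref{lem:SG}(3), we can fix $t_0$ so large that, for all $G$,
\begin{equation}\label{eq:ends}
\area<w\quad\text{and}\quad\pm Z_4<0\qquad\text{at }t=\pm t_0,
\end{equation}
where $Z_4$ is the last coordinate of $Z$. Let $I=[-t_0,t_0]$, and let $Q=\partial B^3$ be a $2$-sphere. Consider a family over $I\times Q$ that has $\kappa\leq3$ and satisfies \eqref{eq:ends}. Lower it relative to $\partial I\times Q$. Then extend $Z'$ over $\partial I\times B^3$, keeping the sign of the last coordinate. This gives a map $\partial(I\times B^3)\to\R^4\setminus\{0\}$. We call its degree the \emph{degree} of the family.

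The degree does not depend on the lowering, and it is invariant under homotopies through families of the same kind. To see this, extend the lowerings at the two ends of a homotopy to an isotopy of the whole homotopy, and apply Lemma \ref{lem:lower} over $I\times Q\times[0,1]$, relative to the boundary.

Identify the trigonometric polynomials of degree at most $1$ with $\R^3$.

\begin{lem}\label{lem:odd}
The family $S_{t,H}$, for $(t,H)\in I\times S^2$, has odd degree.
\end{lem}
\begin{proof}
The family has $\kappa\leq3$ by Lemma \ref{lem:SG}(1). We choose a lowering $\psi$ with $\psi_{t,-H}=\rho\,\psi_{t,H}\,\rho^{-1}$. First lower the family over $I\times\{H_0\}$ for one point $H_0$, and use the symmetry to define $\psi$ over $I\times\{-H_0\}$. Next, extend $\psi$ over a half circle joining $\pm H_0$, lower relative to the boundary, and use the symmetry. Finally, do the same over a hemisphere.

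We obtain $Z'(t,-H)=\rho Z'(t,H)$. Extend $Z'$ to $I\times B^3$ by interpolating radially with the map $(t,v)\mapsto(v,-t)$, so that the extension equals this map near $v=0$. The extension has the same symmetry and the right signs at $t=\pm t_0$. The involution $v\mapsto-v$ is free away from $v=0$, so a small symmetric perturbation makes $0$ a regular value. One zero is at the center, and the others come in pairs.
\end{proof}

\subsection{The family}
Let $\Delta=\{s\in[0,\infty)^{2k}:\sum s_j=2\pi\}$. For $s\in\Delta$, set
\[
\theta_0=0,\qquad\theta_j=s_1+\dots+s_j,\qquad G_s(\theta)=\prod_{j=0}^{2k-1}\sin\frac{\theta-\theta_j}{2}.
\]
Thus $s_j$ is the length of the $j$-th gap between zeros of $G_s$. Let $\Delta'$ be the $3$-dimensional face $\{s_1=\dots=s_m=0\}$.

\begin{lem}\label{lem:base}
The family $S_{t,G_s}$, for $(t,s)\in I\times\partial\Delta'$, has $\kappa\leq3$ and odd degree.
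\end{lem}
\begin{proof}
On $\Delta'$ we have $G_s=\sin^m(\theta/2)\,G'_s$, where $G_s'$ is the product of the factors with $m\leq j\leq m+3$. On $\partial\Delta'$, the polynomial $G_s'$ changes sign at most twice. Since $m$ is even, we can deform $\sin^m(\theta/2)$ linearly to $1$ without affecting the sign changes. By a further homotopy, translate $\theta$ so that the four zeros, as real numbers, have sum $0$. Up to a constant factor, this turns $G'_s$ into $\cos2\theta+H_s$, with $H_s\in\R^3$.

The zeros of a polynomial $\cos2\theta+H$ with four real zeros modulo $2\pi$ form a periodic ordered sequence. The sum of four consecutive terms lies in $2\pi\Z$, and it changes by $2\pi$ when the indices are shifted. So exactly one choice of four consecutive terms has sum $0$. Hence $s\mapsto H_s$ embeds $\Delta'$ in $\R^3$, and the image $U$ of its interior is the open set of all $H$ for which $\cos2\theta+H$ has four simple zeros.

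Let $B_R$ be a large ball containing $\overline U$. The surfaces $S_{t,\cos2\theta+H}$ have $\kappa\leq3$ over $I\times(B_R\setminus U)$. A lowering relative to $t=\pm t_0$ gives a map $Z'$ without zeros on this set. So the families over $I\times\partial U$ and $I\times\partial B_R$ have the same degree up to sign. Finally, if $|H|=R$ and $0\leq\sigma\leq1$, then $\sigma\cos2\theta+H$ changes sign at most twice. This is a homotopy to the family of Lemma \ref{lem:odd}.
\end{proof}

\noindent\emph{Markings.}
Let $s^*$ be the barycenter of $\Delta$, and let $\Sigma=S_{G_{s^*}}\cong N_n$. Let $h_s$ be the piecewise linear monotone map of the circle that takes the gaps of $s^*$ to those of $s$. Define $u_s:\Sigma\to S_{G_s}$ in $\cN$ by sending the slice at $\theta$ to the slice at $h_s(\theta)$. In doing so, keep the closed quadrant, and keep the coordinate $y_1-y_2$ if $G_{s^*}(\theta)\geq0$ and $y_1+y_2$ if $G_{s^*}(\theta)\leq0$. Near $\partial\cN$, where $\zeta=0$, interpolate linearly from $h_s$ to the identity. Outside $\cN$, let $u_s$ be the identity.

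The map $u_s$ is continuous in $s$, and it is a homeomorphism when $s$ is interior. So it is a marking for every $s\in\Delta$, and $g_t\circ u_s$ marks $S_{t,G_s}$.

The points of $\Sigma$ over the $j$-th gap at which the kept coordinate vanishes form a simple closed curve $e_j$. Cyclically consecutive curves cross once, and the other pairs are disjoint. If $s_j=0$, then $u_s(e_j)$ is a point. Hence all members over $I\times\partial\Delta$ are degenerate.

\medskip
\noindent\emph{The ends.}
Increasing $t_0$ if necessary, we apply Proposition \ref{prop:collapse} to the families at $t=\pm t_0$, with $\cK=\{\Pi\}$, $a\equiv1$ and $\varepsilon$ small. We attach the resulting deformations as collars over $t_0\leq|t|\leq t_0+1$. The inequalities \eqref{eq:ends} hold throughout the collars.

This defines a marked family $\Phi$ over the ball $X=[-t_0-1,t_0+1]\times\Delta$. Every member over $\partial X$ is degenerate.

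\subsection{Completion of the proof}
Suppose that a collapsing deformation makes all members of $\Phi$ degenerate. Restrict it to
\[
Y=([0,1]\times\partial X)\cup(\{1\}\times X).
\]
This is a ball whose boundary is $\{0\}\times\partial X=\partial X$. All members over $Y$ are degenerate.

Let $V_i=\Span(e_1,\dots,e_i)\subset H_1(\Sigma)$ for $0\leq i\leq m$. The intersection form is non-degenerate on $V_m$, since $e_1,\dots,e_m$ is a chain of even length. None of $e_{m+1},\dots,e_{m+4}$ lies in $V_m$, since each crosses one of $e_{m+2},e_{m+3}\in V_m^\perp$. The following closed sets cover $Y$:
\begin{align*}
C_i&=\{y:u_y\text{ collapses a class in }V_i\setminus V_{i-1}\},\qquad1\leq i\leq m,\\
C_0&=\{y:u_y\text{ collapses a class outside }V_m\}.
\end{align*}
Let $W=C_0\cap\dots\cap C_m$.

We claim that $\kappa\leq3$ over $W$. There, the span $K$ of the collapsed classes contains $V_m$ and a non-zero class $e\in V_m^\perp$. So $K^\perp\subset V_m^\perp\cap e^\perp$. The latter space has dimension $n-m-1=4$, and $e$ lies in its radical because $e\cdot e=0$. Lemma \ref{lem:rank} proves the claim.

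Let $X_{\rm end}=\{(t,s)\in\partial X:|t|\geq t_0\}$. Lower the family over $W$ relative to $W\cap X_{\rm end}$. This gives a map $Z'$ without zeros on $W$. Set $Z'=Z$ on $X_{\rm end}$, and extend $Z'$ continuously to $Y$. Let $d_i=\dist(\cdot,C_i)$ and $D=(d_i-d_0)_{i=1}^m$. Since $\min_id_i=0$, the zero set of $D$ is $W$. So the map $(D,Z'):Y\to\R^{m+4}$ has no zeros, and its degree on $\partial X$ is $0$.

We now compute this degree in another way. On $\partial X$, set
\[
d_i'=s_i\ \ (1\leq i\leq m),\qquad d_0'=\min(s_{m+1},\dots,s_{m+4}),\qquad D'=(d_i'-d_0')_{i=1}^m.
\]
Where $s\in\partial\Delta$, some $d_i'$ vanishes, and $d_i'=0$ implies $d_i=0$. So if a convex combination of $D$ and $D'$ vanishes at such a point, then the corresponding combinations of $d_i$ and $d_i'$ all vanish, and the point lies in $W$. The other points of $\partial X$ lie in $X_{\rm end}$. In both cases $Z'\neq0$. Therefore $(D',Z')$ also has degree $0$ on $\partial X$.

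The map
\[
s\mapsto\big(D'(s),\ (s_{m+j}-s_{m+4})_{j=1}^3\big)\in\R^m\times\R^3
\]
is positively homogeneous and surjective on $\R^{2k}$, and its fibers are the lines parallel to $(1,\dots,1)$. After normalization, it therefore identifies $\partial\Delta$ with the unit sphere of $\R^m\times\R^3$. Under this identification, $\partial\Delta'$ becomes $\{0\}\times S^2$, and $D'$ becomes a positive multiple of the projection to $\R^m$. On $X_{\rm end}$, the last coordinate of $Z'$ has the signs in \eqref{eq:ends}.

By the reduction property of the Brouwer degree, the degree of $(D',Z')$ is, up to sign, the degree defined by the restriction of $Z'$ to $I\times\partial\Delta'$. This set lies in $W$, so $Z'$ comes from a lowering there. By Lemma \ref{lem:base} the degree is odd, a contradiction. \qed

\section{Short loops and their collapse}\label{sect:collapse}

\subsection{Short loops}
We use the following consequence of \cite[Proposition 5.7]{CLW25}. Let $\Gamma'$ be a closed orientable surface embedded in a closed orientable $3$-manifold, and let $g>\operatorname{genus}(\Gamma')$ and $r>0$. Then every embedded closed orientable surface of genus $g$ that is sufficiently $\bF$-close to $\Gamma'$ contains a simple closed curve of length at most $r$ that is non-zero in $\Z_2$-homology.

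\begin{lem}\label{lem:short}
Let $\cK$ be as in Proposition \ref{prop:collapse}, and let $r>0$. If a surface marked by $u:N_n\to M$ is sufficiently close to $\cK$, then $u$ maps some homologically non-trivial cycle into an open ball of radius $r$.
\end{lem}
\begin{proof}
By compactness we may assume $\cK=\{\Gamma\}$. By approximation we may assume that the surface $S$ is smooth and that $u$ is a homeomorphism. The result just quoted gives a very short simple curve $\tilde c\subset\tilde S$ that is non-zero in $H_1(\tilde S)$. Its projection $c$ is simple. It lies in a small ball $U$ whose boundary is transverse to $S$. We show that $H_1(S\cap U)\to H_1(S)$ is not the zero map.

Suppose that it is. Then $c$ separates $S$ into two pieces $S_1$ and $S_2$. Both are non-orientable, since a lift of an orientable piece would bound $\tilde c$. The images of $H_1(S\cap U)$ and $H_1(S\setminus U)$ in $H_1(S)$ are orthogonal complements, so the second image is all of $H_1(S)$. Since $H_1(S)$ is the direct sum of the images of $H_1(S_1)$ and $H_1(S_2)$, each $S_i\setminus U$ has a non-orientable component. Cap off these two components by disjoint disks in $U$. We obtain two disjoint one-sided surfaces in $M$, which is impossible because $\xi^2\neq0$.
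\end{proof}

\subsection{Proof of Proposition \ref{prop:collapse}}
Let $r_j=10^jr_0$ for $0\leq j\leq d$, with $r_0$ to be chosen. For $\delta$ small depending on $r_0$, every $S$ that is $\delta$-close to $\cK$ satisfies
\begin{equation}\label{eq:ball}
\area(S\cap B_{2r_d}(p))\leq C_\cK\,r_d^2\qquad\text{for all }p\in M.
\end{equation}
We also take $\delta$ so small that Lemma \ref{lem:short} applies with $r=r_0/2$.

Take the barycentric subdivision of a fine triangulation of $\R^d$. Color each vertex by the dimension of the simplex of which it is the barycenter. Open stars of vertices of the same color are disjoint. The conclusion of Lemma \ref{lem:short} is an open condition on $u$. So, if the triangulation is fine enough, each vertex $v$ whose star meets $X_1$ has a non-trivial cycle $e_v$ and a point $p_v$ such that
\[
u_x(e_v)\subset B_{r_0/2}(p_v)\qquad\text{for all }x\in X_1\text{ in the star of }v.
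\]
Let $\beta_v$ be the barycentric coordinate of $v$, and let $a_v=a\min(1,(d+1)\beta_v)$. We apply the maps $\varphi_{p_v,r_j}^{a_v(x)}$, where $j$ is the color of $v$, in order of increasing color. Property (1) is clear.

At a given $x$, at most $d+1$ of these maps differ from the identity. Their composition is supported in $d+1$ balls of radius at most $2r_d$, and it has Lipschitz constant at most $C_0^{d+1}$. By \eqref{eq:ball}, the area increases by at most $(d+1)C_0^{2d+2}C_\cK r_d^2$. The side changes only inside these balls. So (2) holds if $r_0$ is small.

Let $x\in X_1$ and $a(x)=1$. Some vertex $v$, of color $j$ say, has $a_v(x)=1$. The maps of smaller color move points by at most $2(r_0+\dots+r_{j-1})<r_j/4$. So the image of $e_v$ is still in $B_{r_j}(p_v)$ when $\varphi^1_{p_v,r_j}$ is applied, and it is sent to a point. This proves (3). \qed

\appendix
\section{Proof of Theorem \ref{thm:minmax}}\label{app:minmax}

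We first recall the results that we use from \cite{WZ23}. Let $h$ be a smooth function on a closed $3$-manifold, and let $\cA^h=\area(\partial E)-\int_Eh$. This functional extends to the limit pairs $(V,E)$ consisting of a varifold and a set. A surface is \emph{$(\varepsilon,\delta)$-almost minimizing} in an open set if no isotopy supported there lowers $\cA^h$ by $\varepsilon$ without ever raising it by more than $\delta$. A \emph{$K$-admissible collection} consists of $K$ concentric annuli with radii $s_i<r_i$ and $2r_{i+1}<s_i$.

\begin{enumerate}[label=(W\arabic*)]
\item \cite[\S\S3--4]{WZ23} Let smooth separating surfaces $S_j$ of a fixed genus converge to an $\cA^h$-stationary pair. Suppose that there are $K$ and $\varepsilon_j,\delta_j\to0$ such that, for each $K$-admissible collection and all large $j$, the surface $S_j$ is $(\varepsilon_j,\delta_j)$-almost minimizing in one of its annuli. Then the limit is a strongly $\cA^h$-stationary $C^{1,1}$ $h$-boundary, and it is stable in one annulus of each such collection.
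\item \cite[\S5]{WZ23} Consider such limits for the functions $\sigma_ih$, where $\sigma_i\to0$, with bounded area and the same $K$. A subsequence converges to a closed embedded minimal surface with integer multiplicities. Away from finitely many points, the convergence is as ordered graphs with uniform $C^{1,1}$ bounds.
\item \cite[\S6]{WZ23}; see also \cite[Proposition 3.1]{SSWZ26}. Suppose that the limit in (W2) is connected and two-sided, that its multiplicity is odd and at least $3$, and that $h$ changes sign on it. Then it carries a non-zero function $\phi\geq0$ in $W^{1,2}$ such that
\[
\int\langle\nabla\phi,\nabla f\rangle-(\Ric(\nu,\nu)+|A|^2)\phi f\geq0\qquad\text{for all smooth }f\geq0.
\]
\end{enumerate}

Choose an odd function $h$ on $S^3$ whose zero set is a smooth sphere that is not minimal. For small $\sigma>0$, consider the functional $\cA(S)=\area(S)-\frac\sigma2\int_Eh$ on punctate surfaces in $M$. Let $L_\sigma$ be its width over $\Lambda$. Then $L_\sigma\to L$ as $\sigma\to0$, and $\cA<L_\sigma$ over $X_0$.

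\medskip
\noindent\textbf{Step 1. Tightening.}
The tightening map of \cite[\S4]{CD03} and \cite[\S2.2]{WZ23} is defined on the space of pairs of bounded mass, using only the first variation. So it applies to any $\bF$-continuous family. We use it with $\tau$-invariant vector fields, cut off near $X_0$. This gives a minimizing sequence $\Phi_j\in\Lambda$ such that every limit of members with $\cA\to L_\sigma$ is stationary under $\tau$-invariant vector fields. Since $h$ is odd and $\tau$ exchanges the sides, the first variation of $\cA^{\sigma h}$ at such a limit is $\tau$-invariant. So the limit is stationary in $S^3$.

\medskip
\noindent\textbf{Step 2. Almost minimizing members.}
Choose $\varepsilon_j\to0$ with $\max\cA(\Phi_j)\leq L_\sigma+\varepsilon_j/4$, and let $\delta_j=3^{-d}\varepsilon_j/16$. Let $X_j=\{x:\cA(\Phi_j(x))\geq L_\sigma-\varepsilon_j\}$. We claim that, for some $K=K(d)$ and all large $j$, some member over $X_j$ is $(\varepsilon_j,\delta_j)$-almost minimizing in one annulus of every small $K$-admissible collection.

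Otherwise, each $x\in X_j$ has a collection with a violating isotopy in every annulus. By continuity, these isotopies work near $x$ with constants $\varepsilon_j/2$ and $2\delta_j$. Cover $X_j$ by the cubes of a fine grid, each slightly enlarged and contained in one such neighborhood. By Pitts's combinatorial lemma \cite[Proposition 4.9]{Pit81}, we can select one annulus for each cube so that neighboring cubes get disjoint annuli. Run the selected isotopies up to times given by cut-off functions that equal $1$ on the cubes and are supported in the enlarged cubes.

At any parameter, the total increase of $\cA$ from incomplete isotopies is at most $3^d\cdot2\delta_j=\varepsilon_j/8$. Over $X_j$, at least one isotopy is complete. So the new maximum is less than $L_\sigma$, while nothing has changed over $X_0$. This contradiction proves the claim.

Let $S_j$ be these members, and let $P_j$ be their finite sets from Definition \ref{def:punctate}, with $\#P_j\leq N$. A small isotopy of an approximating surface gives a smooth one-sided surface $S'_j$ that equals $S_j$ outside $B_{1/j}(P_j)$, has bounded genus, and satisfies $\bF(S_j',S_j)<1/j$. For a fixed collection and large $j$, each of these balls meets at most one annulus. Isotopies supported in a small annulus of $S^3$ descend to $M$. Hence a subsequence of $\tilde S_j'$ satisfies the hypotheses of (W1), with a constant that depends only on $d$, $N$ and $\bg$.

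\medskip
\noindent\textbf{Step 3. Multiplicity one.}
Let $\sigma\to0$ and apply (W2). The limit is supported on a $\tau$-invariant minimal surface $\tilde\Gamma$, which is connected by Frankel's theorem. The sides converge to a set $E$ whose complement is $\tau E$ and whose boundary lies in $\tilde\Gamma$. So $E$ is a component of $S^3\setminus\tilde\Gamma$. It follows that $\Gamma$ is one-sided, and that the multiplicity is odd.

The odd function $h$ does not vanish identically on $\tilde\Gamma$, so it changes sign there. If the multiplicity were at least $3$, then (W3) with $f=1$ would contradict $\Ric>0$. So the multiplicity is one and $\area(\Gamma)=L$. A diagonal sequence of members converges to $\Gamma$ in $\bF$. The genus bound follows from Lemma \ref{lem:lsc}. \qed

\section{Proof of Lemma \ref{lem:local}}\label{app:local}

We use the selection argument of \cite{AFM13}. Let $E_0$ be a side of $\Gamma$. Normal variations of $\Gamma$ correspond to odd functions on $\tilde\Gamma$. Let $Q$ be the second variation form, and let $\phi_1,\dots,\phi_l$ be orthonormal odd eigenfunctions for its negative eigenvalues. Extend each $\phi_i$ to an odd function on $S^3$, and set
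\[
\mu(E)=\Big(\int_E\phi_i-\int_{E_0}\phi_i\Big)_{i=1}^l.
\]
By non-degeneracy, there is $b>0$ such that $Q(f)+2b\sum\langle f,\phi_i\rangle^2$ is coercive on odd functions in $W^{1,2}$. Call a set $E$ \emph{symmetric} if its complement is $\tau E$.

We claim that $\Per(E)\geq\Per(E_0)$ for every symmetric $E$ that is $L^1$-close to $E_0$ and has $\mu(E)=0$. Suppose instead that $E_j$ are counterexamples with $\varepsilon_j=|E_j\triangle E_0|\to0$. Applying the divergence theorem to an extension of the unit normal of $\tilde\Gamma$ gives a constant $C$ with $\Per(E)\geq\Per(E_0)-C|E\triangle E_0|$ for all $E$. Let $E_j'$ minimize
\[
J_j(E)=\Per(E)+b|\mu(E)|^2+2C(|E\triangle E_0|-\varepsilon_j)_+
\]
among symmetric sets. Then $J_j(E_j')\leq\Per(E_j)<\Per(E_0)$, which forces $|E_j'\triangle E_0|<2\varepsilon_j$.

In small balls, the sets $E_j'$ minimize perimeter up to a fixed multiple of the change in volume. By the regularity theory for such sets \cite{Tam82}, $\partial E_j'$ is the normal graph over $\tilde\Gamma$ of an odd function $f_j$, and $f_j\to0$ in $C^1$. Therefore, for large $j$,
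\[
J_j(E_j')\geq\Per(E_0)+\tfrac12Q(f_j)+b\sum_i\langle f_j,\phi_i\rangle^2-o(\|f_j\|_{W^{1,2}}^2)\geq\Per(E_0).
\]
This contradiction proves the claim.

Let $Y_i$ be $\tau$-invariant vector fields that extend $\phi_i\nu$, where $\nu$ is the outer normal of $E_0$. Then $\mu(F_vE_0)=v+O(|v|^2)$. Also, $A_\Gamma$ has a critical point with negative definite Hessian at $0$. Choose $B$ small, and choose $c>0$ with $A_\Gamma\leq L-3c$ on $\partial B$. If $S$ is $\bF$-close to $\Gamma$, then $A_S$ is $C^2$-close to $A_\Gamma$. This gives the concavity and the bound on $\partial B$. Moreover, if $E$ is the side of $S$, then $v\mapsto\mu(F_vE)$ is uniformly close to $v\mapsto\mu(F_vE_0)$, so it has a zero in $B$ by degree theory. At this zero, $A_S\geq L$ by the claim. \qed

\section{Proof of Theorem \ref{thm:ros}}\label{app:ros}

Suppose that $\Gamma\cong N_3$ is minimal in the round $\RP^3$. Then $\tilde\Gamma$ has genus $2$, so its Hopf differential vanishes at some point $p$. The great sphere $S^2$ tangent to $\tilde\Gamma$ at $p$ is also tangent at $-p$. The intersection $\mathcal G=\tilde\Gamma\cap S^2$ is a finite graph whose vertices have even valence, and the valence at $\pm p$ is at least $6$. So $\chi(\mathcal G)\leq-4$.

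By the two-piece property \cite{Ros95}, $\tilde\Gamma\setminus\mathcal G$ has two components. Since $\chi(\tilde\Gamma)=-2$, both are disks and $\chi(\mathcal G)=-4$. Hence $\mathcal G$ is connected, with the two vertices $\pm p$ and six edges. It cuts $S^2$ into six faces. The map $\tau$ exchanges the sides of $\tilde\Gamma$, so three of the faces lie in each side.

Let $E$ be the side that lies below $\tilde\Gamma$ near $p$, where heights are measured from $S^2$. Since $\tau$ reverses heights and exchanges the sides, $E$ also lies below $\tilde\Gamma$ near $-p$. So at both vertices, $\tilde\Gamma$ lies above $S^2$ exactly over the sectors contained in $E$. The boundary circuits of the upper component of $\tilde\Gamma\setminus\mathcal G$ are therefore the boundaries of the three faces in $E$. But a disk has only one boundary circuit. \qed

\end{document}
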